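\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\jet}{jet}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\supp}{supp}

\title{Rigidity of $u$-Gibbs measures in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

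\begin{document}
\maketitle

\begin{abstract}
We prove that an ergodic $u$-Gibbs measure of a $C^\infty$ partially hyperbolic diffeomorphism is SRB, unless some invariant subbundle outside the fast Oseledets flag is smooth along the strong unstable leaves. (When an exponent is multiple, this subbundle may be random.) There is no assumption on dimensions, bunching or skew product structure, and zero exponents are allowed. Under center bunching $C^2$ regularity suffices, and we obtain a version of Obata's trichotomy for skew products that holds for general partially hyperbolic systems, with center of any dimension.

Both results follow from a theorem on the transverse dimensions of an arbitrary ergodic measure. The proof does not use exponential drift. We blow up the measure in the space of strong unstable leaves, and show that the limits are products along the Oseledets splitting.
\end{abstract}

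\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A basic problem in smooth dynamics is to describe the statistics of Lebesgue almost every orbit. For a $C^2$ partially hyperbolic diffeomorphism, with splitting $E^{ss}\oplus E^c\oplus E^{uu}$, there are canonical candidates. An invariant measure is \textbf{$u$-Gibbs} if its conditional measures on strong unstable leaves are absolutely continuous. Such measures exist, and they include all the limits of the empirical measures of almost every point (see \cite[Chapter 11]{BDV}).

One would like them to be \textbf{SRB}, that is, absolutely continuous along the whole Pesin unstable manifolds, since hyperbolic ergodic SRB measures are physical. Product examples show that this can fail when there is a positive center exponent. The rigidity problem is to show that it fails only in the presence of a special geometric structure. The closest known results are the following.

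\begin{itemize}
\item Brown and Rodriguez Hertz \cite{BR} classified the hyperbolic stationary measures of random surface diffeomorphisms. Obata \cite[Theorem D]{Ob} adapted their theorem to $u$-Gibbs measures of $C^{2+\alpha}$ skew products with surface fibers, under a strong bunching condition and a H\"older condition on $E^{uu}$. He asked whether the skew product hypothesis can be removed.
\item For certain Anosov diffeomorphisms of $\mathbb T^3$ and $\mathbb T^4$, see \cite{ALOS,COP}. Using the work of Katz \cite{Ka}, Eskin, Potrie and Zhang \cite{EPZ} treated $C^\infty$ partially hyperbolic diffeomorphisms in dimension three. There the obstruction is joint integrability to infinite order.
\item Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFR} proved extra invariance of generalized $u$-Gibbs states of $C^\infty$ systems in any dimension. They assume a quantitative non-integrability condition, and apply their result to random walks and to $SL(2,\R)$-actions. For random walks, see also B\'enard--Zhang \cite{BZ}.
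\item Carrasco, Obata, Saghin and Yang \cite{COSY} obtained existence and finiteness of SRB measures for a class of systems whose center is two dimensional and expanding on average.
\end{itemize}

In this work we identify an obstruction that accounts for every non-SRB $u$-Gibbs measure of every $C^\infty$ partially hyperbolic diffeomorphism. The proof uses none of the results above. It also applies in finite regularity, and to measures that are not $u$-Gibbs.

\subsection*{Precise statement of the results}

We use the standard notions of partial hyperbolicity, center bunching and accessibility, as in \cite[Section 2]{Ob}. Let $f$ be a $C^2$ diffeomorphism of a closed manifold $M$, and write $x_t=f^t(x)$. Let $\mu$ be an ergodic measure, with exponents $\lambda_1>\dots>\lambda_r$ and Oseledets bundles $E_1,\dots,E_r$. Put
\[
F_l=E_1\oplus\dots\oplus E_l,\qquad S_l=E_{l+1}\oplus\dots\oplus E_r .
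\]
If $\lambda_l>0$, then $F_l$ is tangent to the strong unstable Pesin manifolds $W^l(x)$, which carry conditional measures $\mu^l_x$. For a partially hyperbolic $f$, the strong unstable foliation is one of the $W^l$.

A \textbf{normal field} along $W^k(x)$ is a section of $TM/TW^k(x)$ over this leaf. At a regular point we identify its value with a vector of $S_k$. If $U$ is a vector space of normal fields, $U(x)$ denotes the space of their values at $x$.

\begin{definition}
An \textbf{invariant system of $C^q$ fields along $W^k$} is a measurable family of probability measures $m_x$ on the set of non-zero, finite dimensional spaces $U$ of $C^q$ normal fields along $W^k(x)$, such that
\[
f_*m_x=m_{f(x)},\qquad m_{x'}=m_x
\]
for $\mu$-almost every $x$ and $\mu^k_x$-almost every $x'$. It is \textbf{non-random} if the $m_x$ are Dirac masses. ``Almost surely'' refers to the measure $dm_x(U)\,d\mu(x)$.
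\end{definition}

Our spaces $U$ will all lie in one finite dimensional measurable bundle, which gives measurability its meaning. The second equality is the essential one: the fields depend on the leaf, and not on a point of it.

\begin{maintheorem}\label{A}
Let $f$ be a $C^\infty$ partially hyperbolic diffeomorphism and let $\mu$ be an ergodic $u$-Gibbs measure. Let $k$ be the largest index such that $\lambda_k>0$ and the $\mu^k_x$ are absolutely continuous. Then either:
\begin{enumerate}
\item $\mu$ is SRB, or
\item there is an invariant system of $C^\infty$ fields along $W^k$ such that, almost surely, $U(x)\ne0$ and $U(x)$ does not contain $E_{k+1}(x)$.
\end{enumerate}
If $\dim E_{k+1}=1$, the system in item 2 can be taken non-random, with $U(x)\subset S_{k+1}(x)$.
\end{maintheorem}

The fast bundles $F_l$ are determined by the past and are always smooth along strong unstable leaves. In item 2, the bundle $F_k\oplus U(x)$ is spanned by smooth fields along these leaves, and it is none of the $F_l$. This is a deterministic counterpart of the non-random stable direction of \cite{BR}. The simplest case reads as follows.

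\begin{corollary}\label{cor}
In Theorem \ref{A}, suppose that $\mu$ has exactly one positive center exponent, counted with multiplicity. Then either $\mu$ is SRB, or almost every strong unstable leaf carries a non-zero $C^\infty$ normal field whose value at Lebesgue almost every point lies in the sum of the Oseledets spaces with non-positive exponent.
\end{corollary}

For instance, suppose that $\dim E^c=1$, and that every smooth section of $E^{ss}\oplus E^{uu}$ along a strong unstable leaf is tangent to the leaf. Then every $u$-Gibbs measure is SRB, whatever the dimensions of the strong bundles.

Now let $f$ be only $C^2$, and \textbf{$u$-center bunched}: at every point,
$\|Df|_{E^c}\|/m(Df|_{E^c})<m(Df|_{E^{uu}})$, where $m(\cdot)$ is the co-norm. For $x'\in W^{uu}(x)$, the \textbf{linear unstable holonomy} $H_{x,x'}:E^c_x\to E^c_{x'}$ is
\begin{equation}\label{hol}
H_{x,x'}w=\lim_{t\to\infty}Df^t\circ I_t\circ Df^{-t}(w)\mod E^{uu}_{x'},
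\end{equation}
where $I_t$ is parallel transport from $x_{-t}$ to $x'_{-t}$. A \textbf{$u$-state} is a measurable family of probability measures on the Grassmannians of the spaces $E^c_x$ that is almost everywhere invariant under $Df$ and under these holonomies. Write $E^c=E^+\oplus E^0\oplus E^-$ according to the sign of the exponents.

\begin{maintheorem}\label{B}
Let $f$ be a $C^2$, $u$-center bunched, partially hyperbolic diffeomorphism and let $\mu$ be an ergodic $u$-Gibbs measure. Then one of the following holds:
\begin{enumerate}
\item $\mu$ is SRB;
\item there is a $u$-state carried by subspaces that meet $E^-$ non-trivially and do not contain $E^+$;
\item the conditional measures of $\mu$ on Pesin stable manifolds are carried by strong stable leaves.
\end{enumerate}
\end{maintheorem}

When $\dim E^c=2$, item 2 says that $E^-$ is invariant under linear unstable holonomies, as in \cite[Theorem D]{Ob}. For skew products, item 3 makes the center disintegration invariant under both holonomies. This leads to the next result, in which the fiber has any dimension.

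\begin{maintheorem}\label{C}
Let $f$ be a $C^2$ skew product with closed fibers over a transitive Anosov diffeomorphism. Suppose that $f$ is partially hyperbolic with center tangent to the fibers, center bunched, and accessible. Then every ergodic $u$-Gibbs measure is SRB or satisfies item 2 of Theorem \ref{B}.
\end{maintheorem}

These theorems follow from a result that needs neither partial hyperbolicity nor the $u$-Gibbs property. Let $\gamma_l\in[0,\dim E_l]$ be the Ledrappier--Young transverse dimensions (see Theorem \ref{LY}). Let $E^s$ be the sum of the $E_l$ with $\lambda_l<0$. For $\lambda_i<0$, put
\[
W_i(x)=\Big\{y:\limsup_{t\to\infty}\tfrac1t\log d(x_t,y_t)<\lambda_i\Big\}.
\]
This is the strong stable Pesin manifold tangent to $S_i$, and $W_r(x)=\{x\}$.

\begin{maintheorem}\label{D}
Let $q\ge0$ be an integer, $f$ a $C^{q+2}$ diffeomorphism, and $\mu$ any ergodic measure. Let $k<j<i$ be indices such that
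\[
\lambda_j>0>\lambda_i\qquad\text{and}\qquad\lambda_{k+1}-\lambda_i<(q+1)\lambda_k .
\]
Then one of the following holds:
\begin{enumerate}
\item $\gamma_l=\dim E_l$ for every $k<l\le j$;
\item there is an invariant system of $C^q$ fields along $W^k$ such that, almost surely,
\begin{itemize}
\item $U(x)$ is a sum of subspaces of $E_{k+1}(x),\dots,E_i(x)$,
\item $U(x)$ does not contain $E_{k+1}(x)\oplus\dots\oplus E_j(x)$,
\item some non-zero field $v\in U$ satisfies $v(x)\in E^s(x)$;
\end{itemize}
\item the stable conditional measure at almost every $x$ is carried by $W_i(x)$.
\end{enumerate}
Moreover, in item 2 the $q$-jet of a non-zero field vanishes nowhere. If $q=0$, the values of a field at two points of the leaf are related by the limit \eqref{hol}, taken modulo $TW^k$. If $f$ is $C^\infty$, the fields can be taken $C^\infty$, after increasing $q$.
\end{maintheorem}

For $C^\infty$ maps one may always take $i=r$, and then item 3 says that $\mu$ has zero entropy.

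\subsection*{Discussion on the techniques and strategy of the proofs}

The proof of Theorem \ref{D} has four steps.

First we linearize the space of leaves. If two leaves have stayed close for a long time in the past, their difference is, to first order, an element of a finite dimensional space $\cJ$ of normal fields. This space depends only on the leaf. Zooming in on the transverse measure of $\mu$ gives random measures $\tau$ on $\cJ$. Approximating leaves by finitely many Taylor coefficients is also a feature of \cite{TZ,EPZ,BEFR}. Averages of blow-ups over scales come from the work of Furstenberg \cite{Fu} and Hochman \cite{Ho}.

The second step is the main point. Zooming commutes with the dynamics, so the law of $\tau$ is invariant under an action of $\mathbb Z\times\R$. For this rank two action, distinct Oseledets spaces have non-proportional exponents. We deduce that $\tau$ is a product along the Oseledets splitting of $\cJ$. The model for this step is the product lemma of Einsiedler and Katok \cite{EK}.

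Third, the Oseledets splitting of $\cJ$ depends on the point of the leaf, while $\tau$ does not. A measure that is a product for two splittings which differ by a shear is invariant under some translations. Either there are enough of these translations, or we obtain item 2. A related phenomenon in the plane is Wu's theorem that an ergodic CP-distribution has only countably many exceptional projections \cite{Wu}. See also \cite{LPTX} for Bernoulli measures on non-integrable surface repellers.

Finally, translation invariance at most scales produces entropy. This step combines local entropy averages, as in Hochman--Shmerkin \cite{HS}, with an argument in the spirit of Ledrappier--Young \cite{LY}.

\subsection*{Further remarks and questions}

The alternatives in our theorems are not exclusive. Item 2 of Theorem \ref{A} can also hold for a trivial reason: for the time one map of a flow, the flow direction provides such a field.

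Item 3 of Theorem \ref{B} is less precise than the $su$-tori obtained in \cite{Ob} for skew products with surface fibers. By Theorem \ref{LY}, it cannot occur if $|\det Df|_{E^{uu}}|\,|\det Df|_{E^{ss}}|>1$ everywhere. Item 2 does not occur for the expanding on average systems with positive exponent gap of \cite{COSY}.

The obstruction in Theorem \ref{A} is of first order. In dimension three, \cite{EPZ} goes further than Corollary \ref{cor}.

\begin{question}
If $\mu$ is not SRB, can item 2 of Theorem \ref{A} be upgraded to joint integrability to infinite order? Can the system always be taken non-random?
\end{question}

\subsection*{Organization of the paper}

Section \ref{s2} collects the tools from Pesin theory. Section \ref{s3} deduces the other theorems from Theorem \ref{D}. Section \ref{s4} proves the product structure of tangent measures, and Section \ref{s5} constructs these measures in the space of leaves. Section \ref{s6} shows that they are non-trivial in a stable direction. Section \ref{s7} contains the entropy estimates and completes the proof.

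\section{Preliminaries}\label{s2}

\subsection{Entropy along strong unstable manifolds}

We write $H(\cdot\mid\cdot)$ for conditional entropy and $I(\cdot\,;\cdot\mid\cdot)$ for conditional mutual information. For a partition $\cP$, put $\cP_a^b=\bigvee_{t=a}^bf^{-t}\cP$.

\begin{theorem}[\cite{Le,LY}]\label{LY}
Let $\lambda_l>0$. There is a measurable partition $\xi^l$ such that $\xi^l(x)$ is a neighborhood of $x$ in $W^l(x)$, and the partitions $f^{-t}\xi^l$ increase to the partition into points. The entropy $h_l=H(f^{-1}\xi^l\mid\xi^l)$ satisfies
\[
h_l=\sum_{l'\le l}\lambda_{l'}\gamma_{l'},\qquad 0\le\gamma_{l'}\le\dim E_{l'}.
\]
It equals $h_\mu(f)$ when $\lambda_l$ is the last positive exponent. The conditional measures $\mu^l_x$ on $\xi^l$ are absolutely continuous if and only if $\gamma_{l'}=\dim E_{l'}$ for all $l'\le l$. In that case their densities are positive.
\end{theorem}

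Applied to $f^{-1}$, this gives a partition $\xi^s$ subordinate to the stable manifolds, with conditional measures $\mu^s_x$. If $H(\cP)<\infty$, then $H(\cP\mid f^{-t}\xi^l)\to0$. Hence
\begin{equation}\label{past}
H(\cP_{-n}^0\mid\xi^l)=o(n),\qquad H(\cP_0^n\mid\xi^l)\le nh_l+o(n).
\end{equation}

\subsection{Lyapunov charts}

Suppose that $f$ is $C^{q+2}$. Fix a small $\varepsilon>0$ and a much smaller $\eta>0$. Rescaling the usual Lyapunov charts \cite{BP} gives charts $\Phi_x=\exp_x\circ\, C_x$ with the following properties.
\begin{itemize}
\item The linear map $C_x$ sends the orthogonal coordinate blocks to the spaces $E_l(x)$, and we use the same names for the blocks. We have $\|C_x\|\le1$ and $\|C_{x_t}^{-1}\|\le\ell(x)e^{\varepsilon|t|}$, with $\ell$ measurable.
\item On the ball of radius $10$, $\Phi_{f(x)}^{-1}f\Phi_x=\Lambda_x+R_x$. Here $\Lambda_x$ is linear, preserves the blocks, and multiplies norms in $E_l$ by a factor between $e^{\lambda_l-\varepsilon}$ and $e^{\lambda_l+\varepsilon}$. The map $R_x$ and its derivative vanish at $0$, and $\|R_x\|_{C^{q+2}}\le\eta$.
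\item If $\lambda_l>0$, the local manifold $W^l_{loc}(x)$ is the graph of a function of $C^{q+2}$-norm $O(\eta)$ over the ball of radius $2$ in $F_l$.
\end{itemize}

By Lusin's theorem, almost all of $M$ is a countable disjoint union of compact sets, called \textbf{boxes}, with the following properties. On each box, $\ell$ is bounded, the charts and the local manifolds vary continuously in the $C^{q+1}$-topology, and the transitions $\Phi_x^{-1}\Phi_y$ are $\eta$-close to the identity in $C^{q+2}$. We write $B(x)$ for the box of $x$.

We use cone estimates in the following form.

\begin{lemma}\label{cone}
Let $a_t,b_t\ge0$ and $c_t=\max(a_t,b_t)$, for $t_0\le t\le t_1$. Suppose that
\[
a_{t+1}\ge e^{\alpha+\varepsilon}a_t-C\eta c_t,\qquad b_{t+1}\le e^{\alpha-\varepsilon}b_t+C\eta c_t .
\]
If $\eta$ is small in terms of $\alpha,\varepsilon,C$, then $e^{-\alpha t}c_t\le\max(e^{-\alpha t_1}a_{t_1},e^{-\alpha t_0}b_{t_0})$ for all $t$.
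\end{lemma}

\begin{proof}
Suppose that $e^{-\alpha t}c_t$ has a positive maximum at $t$. If $c_t=a_t$ and $t<t_1$, the value at $t+1$ is larger. If $c_t=b_t$ and $t>t_0$, the value at $t-1$ is larger.
\end{proof}

The next lemma says that a thin neighborhood of a leaf carries little more entropy than the leaf.

\begin{lemma}\label{thin}
Let $\lambda_l>0$, $H(\cP)<\infty$ and $\delta>0$. For every large $K$ there is $\delta'>0$ with the following property. Let $\zeta$ be a partition such that $\zeta(x)$ lies in the $\delta'$-neighborhood of $W^l_{loc}(x)$, for $x$ outside a set of measure $\delta'$. Then $H(\cP_1^K\mid\zeta)\le K(h_l+\delta)$.
\end{lemma}

\begin{proof}
Since $H(\cP)<\infty$, there is $\delta_1>0$ such that $\mu(E)H_{\mu(\cdot|E)}(\cP)<\delta/3$ whenever $\mu(E)\le3\delta_1$. Choose $\rho>0$ such that $\xi^l(x)\supset W^l_{loc}(x)\cap B(x,2\rho)$ outside a set of measure $\delta_1$. Choose a finite partition $\cQ$ of diameter less than $\rho$. For large $K$ we have $H(\cQ)+\log2<K\delta/3$. By \eqref{past}, there is also a finite partition $\mathcal R$, coarser than $\xi^l$, with $H(\cP_1^K\mid\mathcal R)<K(h_l+\delta/3)$.

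Take a compact set $G$, of measure larger than $1-2\delta_1$, on which the inclusion above holds, $W^l_{loc}$ is continuous, and $\mathcal R$ is locally constant. By compactness there is $\delta'<\delta_1$ such that $\mathcal R(x)=\mathcal R(y)$ whenever $x,y\in G$, $d(x,y)\le\rho$ and $d(y,W^l_{loc}(x))\le\delta'$. Remove from $G$ the exceptional set of $\zeta$. On $G$, the partition $\zeta\vee\cQ$ now refines $\mathcal R$. Hence
\[
H(\cP_1^K\mid\zeta)\le H(\cQ)+\log2+H(\cP_1^K\mid\mathcal R)+\mu(G^c)H_{\mu(\cdot|G^c)}(\cP_1^K)\le K(h_l+\delta).\qedhere
\]
\end{proof}

\subsection{Cylinders}\label{cyl}

Fix $k$ with $\lambda_k>0$, and a box $B_0$ of positive measure.

\begin{lemma}\label{part}
There are a partition $\cP$ of finite entropy, and an increasing sequence of finite partitions $\cQ_n$ with diameters tending to $0$ and $H(\cQ_n)=O(\sqrt n)$, such that:
\begin{enumerate}
\item $\xi^k\vee\cP$ refines $f^{-1}\xi^k$, and $B_0$ is a union of atoms of $\cP$.
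\item For almost every $x$, all large $n$ and all $a\le0\le b$, if $y\in\cQ_n(x)\cap\cP_a^b(x)$ then $|\Phi_{x_t}^{-1}y_t|\le1/2$ for $a\le t\le b$.
\item For almost every $x$ and all large $n$, $B(x_{-t},e^{-2\sqrt n})\subset\cQ_n(x_{-t})$ for $0\le t\le n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Number the atoms of $f^{-1}\xi^k$ inside each atom of $\xi^k$ by decreasing conditional measure. The logarithm of this number has integral at most $h_k$, so the number defines a partition of finite entropy. Let $\cP$ refine it, and refine $\{B_0,B_0^c\}$.

For $x\in B_0$, let $n(x)$ be the sum of the forward and backward return times to $B_0$. This function is integrable. By Ma\~n\'e's lemma \cite{Ma}, we may therefore require that $\operatorname{diam}\cP(x)\le e^{-An(x)}$ on $B_0$, for any given $A$. For large $A$, this gives item 2 from each visit to $B_0$ until the neighboring visits. The partition $\cQ_n$ takes care of the times before the first visit.

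For $\cQ_n$, embed $M$ in a Euclidean space and take the cubes of side about $e^{-\sqrt n}$ of a randomly translated dyadic grid. The expected measure of the $e^{-2\sqrt n}$-neighborhood of their boundaries is $O(e^{-\sqrt n})$. Item 3 follows from the Borel--Cantelli lemma.
\end{proof}

Item 1 implies
\begin{equation}\label{future}
H(\cP_0^n\mid\xi^k)\ge nh_k .
\end{equation}
Let $\mathcal B_n$ be the partition into the first $n$ boxes and the rest of $M$. Our \textbf{cylinders} are the atoms of
\[
\cC_n=\mathcal B_n\vee\cQ_n\vee\cP_{-n}^0 .
\]
We also need a version with small boundary. Choose partitions $\cP^{(n)}$, coarser than $\cQ_n$, with $H(\cP\mid\cP^{(n)})+H(\cP^{(n)}\mid\cP)\to0$. Let $\cC'_n$ be the join of the $f^t\cP^{(n)}$ for $n^{2/3}\le t\le n$. Then
\begin{equation}\label{equiv}
H(\cC_n\mid\cC_n')+H(\cC_n'\mid\cC_n)=o(n).
\end{equation}
By item 3, for almost every $x$ and all large $n$,
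\begin{equation}\label{open}
d(x_{-t},y_{-t})<e^{-2\sqrt n}\ \text{ for } n^{2/3}\le t\le n\quad\Longrightarrow\quad y\in\cC_n'(x).
\end{equation}

\section{Proof of Theorems \ref{A}, \ref{B} and \ref{C} assuming Theorem \ref{D}}\label{s3}

\begin{proof}[Proof of Theorem \ref{A} and Corollary \ref{cor}]
Suppose that $\mu$ is not SRB. Then $\lambda_{k+1}>0$, and $\gamma_{k+1}<\dim E_{k+1}$ by the choice of $k$. Since $\mu$ has positive entropy, $\lambda_r<0$ and the $\mu^s_x$ are not Dirac masses. Apply Theorem \ref{D} with $j=k+1$, $i=r$ and $q$ large. Only item 2 is possible. A field whose $q$-jet vanishes nowhere has a zero set of Lebesgue measure zero. Since $m_x$ is constant along the leaf and $\mu_x^k$ is absolutely continuous, $U(x)\ne0$ almost surely.

If $E_{k+1}$ is a line, then $U(x)\subset S_{k+1}(x)$, because $U(x)$ is a sum of subspaces of Oseledets spaces. The sum of the spaces in the support of $m_x$ is then a non-random system with the same property.

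In the corollary, $W^k=W^{uu}$. The fields of the non-random system take values in $S_{k+1}$ at Lebesgue almost every point of $\xi^k(x)$, hence of the whole leaf by invariance.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
If $E^+=0$, item 1 holds. If $E^-=0$, item 3 holds. Otherwise define $k<j<i$ by $F_k=E^{uu}$, $F_j=E^{uu}\oplus E^+$ and $S_i=E^{ss}$. Integrating the logarithm of the bunching inequality gives $\lambda_{k+1}-\lambda_i<\lambda_k$. So Theorem \ref{D} applies with $q=0$.

Its item 1 gives the SRB property, by Theorem \ref{LY}. Its item 3 is our item 3. In its item 2, the fields are invariant under \eqref{hol}, and the non-zero ones vanish nowhere. Thus the image of $m_x$ under $U\mapsto U(x)$ is the required $u$-state.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
We show that item 3 of Theorem \ref{B} implies item 1. The first part of the argument follows \cite{Ob}. Let $g$ be the base map, $\nu$ the projection of $\mu$, and $h^{uu},h^{ss}$ the entropies of $\mu$ along the strong foliations. By \cite[Theorem A]{TY}, both are at most $h_\nu(g)$, with equality exactly when the center disintegration is invariant under the corresponding holonomies.

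Since $\mu$ is $u$-Gibbs, $h^{uu}$ is the sum of the positive exponents of $\nu$. By Ruelle's inequality, $h^{uu}=h_\nu(g)$ and $\nu$ is the SRB measure of $g$. Item 3 gives $h^{ss}=h_\mu(f)\ge h_\nu(g)$. So the disintegration is invariant under both holonomies. The measure $\nu$ has full support and local product structure. Hence the disintegration has a continuous version that is invariant everywhere \cite{AV}.

The holonomies are $C^1$ by center bunching \cite{PSW}. By accessibility, each fiber measure is therefore preserved by a transitive group of $C^1$ diffeomorphisms. Its upper density with respect to volume is finite at some point, hence at every point, so it is absolutely continuous. Thus $\mu$ is absolutely continuous along the center-unstable leaves. The Pesin unstable lamination is absolutely continuous inside these leaves, so $\mu$ is SRB.
\end{proof}

\section{The product structure of tangent measures}\label{s4}

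\subsection{Blow-ups}

For a finite dimensional vector space $\cV$, let $\cM(\cV)$ be the set of Radon measures whose support contains $0$, taken up to a positive factor. We give it the vague topology, after normalizing the integral of a fixed bump function at $0$.

Fix a bounded measurable map $Z:M\to\R^p$, numbers $0<\kappa_1<\kappa_2$, and a sequence of countable partitions $\cC_n$. Let $\sigma_{n,x}$ be the law of $Z$ conditioned on $\cC_n(x)$. The \textbf{blow-up} $\tau_{n,m,x}\in\cM(\R^p)$ is the image of $\sigma_{n,x}$ under $z\mapsto e^m(z-Z(x))$. We always choose $x$ according to $\mu$, and $m$ independently and uniformly in $[\kappa_1n,\kappa_2n]$. Let $\cZ_m$ be the pull-back by $Z$ of the partition into dyadic cubes with side in $(e^{-m}/2,e^{-m}]$.

For any probability measure $\sigma$ on $\R^p$ and $0<a\le b$, summing over the cubes of a grid gives
\begin{equation}\label{doub}
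\int\frac{\sigma(B(z,b))}{\sigma(B(z,a))}\,d\sigma(z)\le C(b/a)^p .
\end{equation}
The same holds with $B(z,a)$ replaced by the cube containing $z$ in a grid of mesh $a$.

It follows that the laws of the pairs $(x,\tau_{n,m,x})$ are tight. Each limit along a subsequence has the form $dP_x(\tau)\,d\mu(x)$, and we call $(P_x)$ a \textbf{limit family}. Since the first marginal is fixed, the convergence holds for all bounded test functions that are measurable in $x$ and continuous in $\tau$.

\begin{lemma}\label{comp}
If $H(\cC_n\mid\cC_n')+H(\cC_n'\mid\cC_n)=o(n)$, then the distance between the blow-ups defined by $\cC_n$ and by $\cC'_n$ tends to $0$ in probability.
\end{lemma}

\begin{proof}
Passing through the join, we may assume that $\cC_n'$ refines $\cC_n$. For fixed $K$, the chain rule gives
\[
\int_{\kappa_1n}^{\kappa_2n}I(\cC_n';\cZ_{m+K}\mid\cZ_{m-K}\vee\cC_n)\,dm\le2K\,H(\cC_n'\mid\cC_n)=o(n).
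\]
Restrict the two conditional laws of $Z$ to the cube of level $m-K$ containing $Z(x)$, and normalize them. By Pinsker's inequality, the masses they give to the cubes of level $m+K$ are asymptotically equal, in probability.

This holds for every translate of the grid. For a proportion $1-O(e^{-K/2})$ of the translates, the large cube contains $B(Z(x),e^{K/2-m})$. By \eqref{doub}, the relative mass of $B(Z(x),e^{-m})$ in this cube is bounded below in probability. So the blow-ups asymptotically agree on $B(0,e^{K/2})$, at resolution $e^{-K}$. Let $K\to\infty$.
\end{proof}

A probability measure $P$ on $\cM(\cV)$ is \textbf{scale invariant} if it is invariant under all dilations. It is \textbf{centered} if the origin is a typical point, in the following sense. For all $R,\delta>0$, one can couple a measure $\tau$ of law $P$, a random probability measure $\rho$ on $\cV$, and a point $X$, so that:
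\begin{itemize}
\item the law of $X$ given $\rho$ is $\rho$;
\item with probability at least $1-\delta$, the translate of $\rho$ by $-X$ is proportional to $\tau$ on $B(0,R)$.
\end{itemize}

\begin{lemma}\label{cent}
Suppose that the diameter of $\cC_n$ tends to $0$. In every limit family, almost every $P_x$ is scale invariant and centered. If its measures are carried by a subspace of $\R^p$, it is centered in that subspace.
\end{lemma}

\begin{proof}
Scale invariance follows from the average over $m$. Take $X$ uniform in $[0,1)^p$ and independent of $(x,\tau)$. Let $\rho$ be the normalized restriction to $[0,1)^p$ of the translate of $\tau$ by $X$.

For $\tau=\tau_{n,m,x}$, the point $X$ represents the position of $Z(x)$ in its cell for a uniformly translated grid. Given the grid, the cell and $\cC_n(x)$, it has law $\rho$. The map $(\tau,X)\mapsto\rho$ is continuous at almost every point, and $\cC_n(x)$ determines $x$ up to an error tending to $0$. So, in the limit, $X$ has law $\rho$ given $(x,\rho)$.

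By scale invariance we may replace the unit cube by an arbitrarily large one, which gives the definition. For the last assertion, translate $\rho$ and $X$ so that $\rho$ has barycenter $0$.
\end{proof}

\subsection{Products and shears}

\begin{proposition}\label{prod}
Let $A$ be a linear cocycle over $(f,\mu)$ on a finite dimensional bundle $\cV$, with $\log\|A^{\pm1}\|$ integrable. Let $P_x$ be a measurable family of scale invariant, centered laws on $\cM(\cV_x)$ with $(A_x)_*P_x=P_{f(x)}$. Then, almost surely, $\tau$ is a product of measures on the Oseledets spaces of $\cV_x$.
\end{proposition}

\begin{proof}
Write $\cV=\cV_1\oplus\cV'$, where $\cV_1$ is the top Oseledets space and $\cV'$ is the sum of the others. It suffices to prove that $\tau=\tau_1\times\tau'$. Indeed, the law of $\tau'$ is then equivariant and scale invariant. It is also centered: condition $\rho$ on the cell of $X$ in a large, randomly translated product grid, and project to $\cV'$. So we can conclude by induction.

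By scale invariance, we may multiply $A$ by a constant and assume that the top exponent is $0$. Choose measurable orthonormal frames, using a Lyapunov norm on $\cV'$. Then, for some $g>0$,
\[
\|(A^t|_{\cV_1})^{\pm1}\|=e^{o(t)},\qquad\|A|_{\cV'}\|\le e^{-g}.
\]
Fix $K$. Take a uniformly translated unit grid in $\cV_x$. Restrict $\tau$ to the cell containing $0$, normalize, and subdivide the cell into cubes of side $2^{-K}$. Let $\iota(x)$ be the expected mutual information between the $\cV_1$-coordinate and the $\cV'$-coordinate of the small cube. This information is bounded by a constant $C_K$. We claim that $\iota=0$ almost everywhere.

Fix a typical $x$, integers $s,N$, and $\delta>0$. For $0\le t<N$, pull back by $A^{st}$ the unit grid at $x_{st}$ and its subdivision, with independent uniform translations. We obtain partitions $\alpha_t$ of $\cV_1$ and $\beta_t$ of $\cV'$, with refinements $\alpha'_t$ and $\beta'_t$. Take $(\rho,X)$ as in the definition of centered, independent of the grids, with $R$ larger than the diameters of all these cells. Compute all entropies with respect to $\rho$. By equivariance,
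\[
\iota(x_{st})\le\mathbb E\,I(\alpha_t';\beta_t'\mid\alpha_t\vee\beta_t)+C_K\delta .
\]

Let $\alpha_*$ be a uniformly translated grid of $\cV_1$ with mesh $e^{\delta N}$. Put $\alpha=\bigvee_t\alpha_t'$ and $\beta_{>t}=\bigvee_{t'>t}\beta'_{t'}$. The cells of $\alpha_t$ have diameter $e^{o(N)}$. In the frame at time $st'$, the cells of $\beta_t$ have diameter $O(e^{-gs(t'-t)})$. So the cell $\alpha_t(X)\times\beta_t(X)$ lies in one atom of $\alpha_*\vee\beta_{>t}$, except with probability $O(2^Ke^{-gs})+o(1)$ as $N\to\infty$. Up to an error of $C_K$ times this probability, $\mathbb E\,I(\alpha_t';\beta_t'\mid\alpha_t\vee\beta_t)$ is thus bounded by
\[
\mathbb E\,I(\alpha_t';\beta_t'\mid\alpha_t\vee\beta_t\vee\alpha_*\vee\beta_{>t})\le\mathbb E\,I(\alpha;\beta_t'\mid\alpha_*\vee\beta_{>t}).
\]
By the chain rule, the sum over $t$ of the right hand sides is at most $\mathbb E\,H(\alpha\mid\alpha_*)$. For large $N$, the partition $\alpha$ cuts a cell of $\alpha_*$ along at most $e^{2\delta N}$ hyperplanes. Hence $H(\alpha\mid\alpha_*)\le C\delta N$.

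Divide by $N$, let $N\to\infty$ and $\delta\to0$, and integrate in $x$. By Birkhoff's theorem, $\int\iota\,d\mu\le C'_Ke^{-gs}$. Since $s$ is arbitrary, the claim follows.

The claim holds for all $K$, so $\tau$ is a product on almost every unit cube containing $0$. By scale invariance, the same holds on arbitrarily large cubes. Thus $\tau=\tau_1\times\tau'$.
\end{proof}

Let $\Span(\tau)$ be the linear span of $\supp\tau$. Let $\Inv(\tau)$ be the largest linear subspace whose translations preserve $\tau$.

\begin{lemma}\label{shear}
Let $P$ be scale invariant. The following holds for $P$-almost every $\tau$. If $\tau$ is a product for a splitting of $\cV$, then $\Inv(\tau)$ and $\Span(\tau)$ are sums of subspaces of the factors. If $\tau$ is a product for both $\cV=F\oplus S$ and $\cV=F\oplus S'$, then
\[
\Inv(\tau)+(\Span(\tau)\cap S)=\Inv(\tau)+(\Span(\tau)\cap S').
\]
\end{lemma}

\begin{proof}
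The vectors $v$ such that $\tau(\cdot+v)=e^{c(v)}\tau$ for some number $c(v)$ form a closed subgroup $G$, and $c$ is a continuous homomorphism. Let $G^0$ be the identity component of $G$. Dilations rescale both the distance from $G^0$ to $G\setminus G^0$ and the norm of $c|_{G^0}$. By scale invariance, the first is almost surely infinite and the second is zero. Thus $G=\Inv(\tau)$. For a product measure, $G$ and the support are products, which proves the first assertion.

Write $S'$ as the graph of a linear map $\phi:S\to F$. Then $\tau=\tau_F\times\tau_S$, and $\tau$ is also the image of a product $\tau'_F\times\tau'_S$ under $(a,b)\mapsto(a+\phi b,b)$. Disintegrating over $S$, we see that $\tau_F$ is proportional to the translate of $\tau_F'$ by $\phi b$, for $\tau_S$-almost every $b$. This is a closed condition on $b$, so it holds on $\supp\tau_S$, which contains $0$. Hence $\phi(\supp\tau_S)\subset G=\Inv(\tau)$. Finally, $\Span(\tau)\cap S$ is spanned by $\supp\tau_S$, and $\Span(\tau)\cap S'$ is its image under $\mathrm{id}+\phi$.
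\end{proof}

\section{Blowing up the space of strong unstable leaves}\label{s5}

From now on we are in the setting of Theorem \ref{D}. The \textbf{weights} are the numbers $\lambda_l-\lambda_{l_1}-\dots-\lambda_{l_a}$, with $0\le a\le q$ and $l_1,\dots,l_a\le k<l$. Choose
\[
|\lambda_i|<\kappa_1<\kappa_2<\kappa<\kappa_*<\min\{(q+1)\lambda_k-\lambda_{k+1},\ |\lambda_{i+1}|\},
\]
where $|\lambda_{r+1}|=\infty$, so that $-\kappa$ is not a weight. The ratio $\kappa_2/\kappa_1$ can be taken as close to $1$ as we wish. Then choose $\varepsilon$ small, and the charts and partitions of Section \ref{s2}.

\subsection{The graph transform}

Consider functions $\psi$ from the unit ball of $F_k$ to $S_k$, in the chart at $x$. Call $\psi$ \textbf{admissible} if $|\psi(0)|\le1$ and its derivatives of orders $1,\dots,q+2$ are bounded by $\sqrt\eta$. Let $\psi_x$ be the function whose graph lies in $W^k_{loc}(x)$. We identify functions with normal fields along this graph.

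The graph transform is $\Gamma_x\psi=h_\psi\circ g_\psi^{-1}$, where $(g_\psi,h_\psi)=(\Lambda_x+R_x)\circ(\mathrm{id},\psi)$. It preserves the bounds on the derivatives, and $\Gamma_x\psi_x=\psi_{f(x)}$.

Let $\jet\psi$ be the Taylor polynomial of order $q$ at $0$. The space of these polynomials splits into blocks indexed by the weights. On the block of weight $w$, the map $\psi\mapsto\Lambda_x\psi\Lambda_x^{-1}$ multiplies norms by $e^{w+O(\varepsilon)}$. Let $|\jet\psi|$ be the maximum of the norms of the components, and put
\[
\|\psi\|=\max\big(|\jet\psi|,\ \sup|D^{q+1}\psi|\big).
\]

Let $\psi$ be admissible, $\Delta=\psi-\psi_x$ and $\Delta'=\Gamma_x\psi-\psi_{f(x)}$. Both $g_\psi-g_{\psi_x}$ and $h_\psi-h_{\psi_x}-\Lambda_x\Delta$ are $O(\eta\|\Delta\|)$ in $C^{q+1}$, and all the maps involved are bounded in $C^{q+2}$. Hence
\[
\Delta'=\Lambda_x\,\Delta\circ g_{\psi_x}^{-1}+O(\eta\|\Delta\|)\quad\text{in }C^{q+1}.
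\]
The map $g_{\psi_x}^{-1}$ fixes $0$ and is $O(\eta)$-close to $\Lambda_x^{-1}$ in $C^{q+2}$. By the chain rule,
\begin{equation}\label{gt}
\begin{aligned}
|\jet\Delta'-\Lambda_x(\jet\Delta)\Lambda_x^{-1}|&\le C\eta\|\Delta\|,\\
\sup|D^{q+1}\Delta'|&\le e^{\lambda_{k+1}-(q+1)\lambda_k+C\varepsilon}\sup|D^{q+1}\Delta|+C\eta\|\Delta\|.
\end{aligned}
\end{equation}

Let $A_x$ be the action of $f_*$ on $q$-jets of normal fields at $x$. In the charts, $A_x^{\pm1}$ are uniformly bounded. The point $u=g_\psi^{-1}(0)$ is $O(|\Delta(0)|)$, and $\jet\Gamma_x\psi$ is a $C^2$ function of $u$ and of the $q$-jet of $\psi$ at $u$. Taylor's formula gives
\begin{equation}\label{lin}
|\jet\Delta'-A_x\jet\Delta|\le C\,|\jet\Delta|\,\|\Delta\|.
\end{equation}

\subsection{The tangent space to the space of leaves}

Let $\cJ(x)$ be the space of $C^{q,1}$ normal fields $v$ along $W^k(x)$ such that, for every compact ball $K$ of this leaf,
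\[
\limsup_{t\to\infty}\tfrac1t\log\|f_*^{-t}v\|_{C^{q,1}(f^{-t}K)}\le\kappa_* .
\]
Here the norm is defined with Riemannian covariant derivatives. Clearly $\cJ(x)$ depends only on the leaf, and $f_*\cJ(x)=\cJ(f(x))$.

\begin{lemma}\label{J}
The $q$-jet of a non-zero $v\in\cJ(x)$ vanishes nowhere, and $v(x)\in E_{k+1}\oplus\dots\oplus E_i$. If $q=0$, the values of $v$ are related by \eqref{hol}. If $f$ is $C^\infty$, $\kappa_*$ is fixed and $q$ is large enough, then $v$ is $C^\infty$.
\end{lemma}

\begin{proof}
We ignore factors $e^{o(t)}$. The set $f^{-t}K$ has diameter at most $e^{-\lambda_kt}$, and over it $Df^t$ has norm at most $e^{\lambda_{k+1}t}$ on the normal bundle. If the $q$-jet of $v$ vanishes at a point of $K$, then Taylor's formula for $f_*^{-t}v$ gives
\[
\sup_K|v|\le e^{(\lambda_{k+1}+\kappa_*-(q+1)\lambda_k)t}\longrightarrow0 .
\]
For $q=0$, the same estimate bounds the difference between $v(x')$ and the $t$-th term of \eqref{hol}, with $w=v(x)$. The value $v(x)$ has no component in $S_i$, because $\kappa_*<|\lambda_{i+1}|$. Finally, the finite dimensional spaces $\cJ(x)$ decrease as $q$ grows, so they stabilize.
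\end{proof}

Through $v\mapsto\jet v$, we regard $\cJ$ as an invariant measurable subbundle of the bundle of jets. Split it as $\cJ=\cJ^{\ge0}\oplus\cJ^-$, according to the sign of the exponents of $A$. Evaluation at $x$ is equivariant. So it maps each Oseledets space of $\cJ(x)$ into the space $E_l(x)$ with the same exponent, or to $0$ if there is none.

If $y\in B(x)$, there is an admissible function $\psi_{x,y}$ at $x$ whose graph lies in $W^k_{loc}(y)$. Put $\Delta_{x,y}=\psi_{x,y}-\psi_x$. Choose a point $o$ in each box, and define on that box
\[
Z(y)=\jet\psi_{o,y}\in\R^p .
\]
This is our coordinate on the space of leaves. It is bounded. Two points of a box that are close inside a leaf have the same image, so $Z$ takes countably many values on each leaf.

Let $\Theta_x:\cJ(x)\to\R^p$ send a field to its $q$-jet at the point of $W^k_{loc}(x)$ above $0$, in the chart at $o$. By Lemma \ref{J}, $\Theta_x$ is injective.

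We say that $y\in B(x)$ \textbf{follows $x$ for time $n$} if there are admissible functions $\psi_t$ at $x_{-t}$, for $0\le t\le n$, such that $\psi_0=\psi_{x,y}$ and $\psi_{t-1}=\Gamma_{x_{-t}}\psi_t$.

\begin{lemma}\label{geo}
Fix a typical $x$. Suppose that $y$ follows $x$ for time $n$, and put $\rho=|\jet\Delta_{x,y}|+e^{-\kappa n}$. Then $\|\Delta_{x,y}\|\le C\rho$. Moreover, there is $v=v(x,y)\in\cJ(x)$ such that, uniformly in $y$ and $n$ as $\rho\to0$,
\[
\jet\Delta_{x,y}=\jet v+o(\rho),\qquad Z(y)-Z(x)=\Theta_xv+o(\rho).
\]
\end{lemma}

\begin{proof}
Let $\Delta_t=\psi_t-\psi_{x_{-t}}$. We apply Lemma \ref{cone} between the times $-n$ and $0$, with $\alpha=-\kappa$. For $a$ we take the norm of the components of the jet with weight larger than $-\kappa$. For $b$ we take the maximum of the other components and of the derivative of order $q+1$. The hypotheses hold by \eqref{gt}, and we obtain
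\[
\|\Delta_t\|\le Ce^{\kappa t}\rho\qquad(0\le t\le n).
\]

Take any sequence with $\rho\to0$, so that $n\to\infty$. By Ascoli's theorem, along a subsequence each $\Delta_t/\rho$ converges in $C^q$ to a field $v_t$ of $C^{q,1}$-norm at most $Ce^{\kappa t}$. The linearization of the graph transform is $f_*$, so $v_{t-1}$ is a restriction of $f_*v_t$. These fields therefore define a field $v$ on the whole leaf. Passing from the charts to Riemannian norms costs a factor $e^{O(\varepsilon)t}$, so $v\in\cJ(x)$.

Hence $\Delta_{x,y}$ is within $o(\rho)$ of $\cJ(x)$ in the $C^q$-norm, which gives the first formula. The second follows by linearizing the change from the chart at $x$ to the chart at $o$. As in \eqref{lin}, the error is $O(\|\Delta_{x,y}\|^2)$.
\end{proof}

This lemma applies to cylinders. Let $n'\le n$ be the largest integer with $x_{-n'}\in B_0$, so that $n'=n-o(n)$. If $n$ is large and $y\in\cC_n(x)$, then $y\in B(x)$ and $y_{-n'}\in B_0$. By Lemma \ref{part}, the graph transforms of $\psi_{x_{-n'},y_{-n'}}$ pass through the points $y_{-t}$ and remain admissible. So $y$ follows $x$ for time $n'$. Also, $\rho\to0$ by continuity on $B(x)$. We conclude that, uniformly in $y\in\cC_n(x)$ as $n\to\infty$,
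\begin{equation}\label{first}
Z(y)-Z(x)=\Theta_xv+o(|v|+e^{-\kappa_2n}),\qquad\|\Delta_{x,y}\|=O\big(|Z(y)-Z(x)|+e^{-\kappa_2n}\big).
\end{equation}

\subsection{The limit families}

We apply Section \ref{s4} to this map $Z$ and to the cylinders $\cC_n$. By \eqref{first}, in every limit family the measures $\tau$ are carried by $\Theta_x\cJ(x)$. Using $\Theta_x$, we regard them as measures on $\cJ(x)$.

\begin{proposition}\label{inv}
For every limit family, $\mu$-almost every $x$ and $\mu_x^k$-almost every $x'$,
\[
f_*P_x=P_{f(x)},\qquad P_{x'}=P_x,\qquad\cJ^{\ge0}(x')=\cJ^{\ge0}(x).
\]
\end{proposition}

\begin{proof}
The partition $\cC_n\vee f^{-1}\cC_n$ has entropy $o(n)$ relative to both $\cC_n$ and $f^{-1}\cC_n$. By Lemma \ref{comp}, we may use it to blow up both $Z$ and $Z\circ f$. For $y$ in the atom of $x$, \eqref{lin} and Lemma \ref{geo} give
\[
v(f(x),f(y))=f_*v(x,y)+o(|v(x,y)|+e^{-\kappa_2n}).
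\]
By \eqref{first}, the two blow-ups are asymptotically related by $\Theta_{f(x)}f_*\Theta_x^{-1}$. This proves the first identity.

Let $\nu$ be the measure $d\mu^k_x(x')\,d\mu(x)$ on pairs. Call a pair \textbf{adjacent} if $B(x)=B(x')$ and $Z(x)=Z(x')$. In that case $\Theta_x=\Theta_{x'}$. By \eqref{equiv} and Lemma \ref{comp}, we may define the blow-ups with $\cC_n'$. By \eqref{open}, for almost every adjacent pair and all large $n$, the blow-ups at $x$ and at $x'$ are then equal.

Let $\varphi$ be a bounded continuous function on $\cM(\R^p)$. Along the subsequence defining the limit family, the average over $m$ of $\varphi(\tau_{n,m,x})$ converges weakly in $L^2(\mu)$ to $\int\varphi\,dP_x$. Both marginals of $\nu$ equal $\mu$. Hence $P_x=P_{x'}$ for almost every adjacent pair.

Each atom of $\xi^k$ has countably many adjacency classes, and $f^{-t}\xi^k$ increases to the partition into points. By martingale convergence, $(x_{-t},x'_{-t})$ is adjacent with probability tending to $1$. The law of this pair is absolutely continuous with respect to $\nu$. So the second identity follows from the first.

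For the same reason, almost every pair has arbitrarily large times $t$ at which $(x_{-t},x'_{-t})$ is adjacent and, at both points, the norms $|\jet v|$ and $|\Theta v|$ are comparable with a constant independent of $t$. Hence each $v\in\cJ(x)$ has the same backward exponent at $x$ and at $x'$. This exponent determines whether $v\in\cJ^{\ge0}$.
\end{proof}

\section{Stable displacements}\label{s6}

\begin{proposition}\label{stable}
Suppose that item 3 of Theorem \ref{D} fails. Then in every limit family, almost surely, $\supp\tau$ contains a non-zero vector of $\cJ^-(x)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the asymptotic displacement.}
Take $x$ typical for $\mu$ and $y$ typical for $\mu^s_x$. By martingale convergence, $y_t\in B(x_t)$ for arbitrarily large $t$. From such a time on, the leaf of $y_t$ contains an admissible graph through $y_t$ in the chart at $x_t$, and these graphs are related by the graph transform. Let $\Delta_t$ be their differences with $\psi_{x_t}$.

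The point $y_t$ lies on the local stable manifold of $x_t$. So $|\Delta_t(0)|$ is comparable to $|\Phi_{x_t}^{-1}y_t|$, and it decays exponentially. The weights of all the derivatives of positive order are negative. By \eqref{gt}, $\|\Delta_t\|$ decays exponentially, at a rate independent of $x$ and $y$.

Let $\chi<0$ be the essential supremum, over $(x,y)$, of $\limsup\frac1t\log|\jet\Delta_t|$. With positive probability $y\notin W_i(x)$, so $\chi\ge\lambda_i>-\kappa_1$. By \eqref{lin}, for some small $c>0$,
\[
\jet\Delta_{t+1}=A_{x_t}\jet\Delta_t+O(e^{(\chi-2c)t}).
\]
As in \cite{Ru}, we sum the errors from $t$ to $\infty$ in the Oseledets spaces with exponent at least $\chi$, and up to time $t$ in the others. Decreasing $c$ if necessary, we get
\begin{equation}\label{asy}
\jet\Delta_t=A^tw(x,y)+O(e^{(\chi-c)t}),
\end{equation}
where $w(x,y)$ is either $0$ or a jet in the Oseledets space of exponent $\chi$. By the definition of $\chi$, it is non-zero with positive probability. Also, $w(f(x),f(y))=A_xw(x,y)$.

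Let $V(x)$ be the span of the support of the law of $w(x,\cdot)$. Since $f_*\mu^s_x\ll\mu^s_{f(x)}$, we have $A_xV(x)\subset V(f(x))$. By ergodicity, $V$ is a non-zero invariant subbundle. Choose a basis of $V(x)$ inside that support. Looking at small neighborhoods of the basis vectors, we find $c(x)>0$ such that every linear map $A'$ from $V(x)$ to the space of jets satisfies
\begin{equation}\label{nondeg}
\mu^s_x\big\{y:\ c(x)\|A'\|\le|A'w(x,y)|\le\|A'\|/c(x)\big\}\ge4c(x).
\end{equation}

\emph{Step 2: reaching a given scale.}
Fix $\delta>0$. There are $c_0>0$ and a set $G$, with $\mu(G)>1-\delta$, such that the following holds for $x\in G$. We have $c(x)\ge c_0$. Moreover, the initial time and the constants of Step 1 are uniformly bounded for $y$ outside a set of $\mu^s_x$-measure $c_0$.

Put $a_T(x)=\|A^T|_{V(x_{-T})}\|=e^{\chi T+o(T)}$. Let $T=T(x,m)$ be the first time with $a_T(x)\le e^{-m}$. The ratios of consecutive numbers $a_T$ are uniformly bounded. So $a_T(x)$ is comparable to $e^{-m}$, and each value of $T$ is taken on a set of $m$ of bounded length. By Birkhoff's theorem, for large $n$ we have $x_{-T}\in G$ with probability at least $1-C\delta$. Since $|\chi|<\kappa_1$, we also have $T\ge(1+c')n$ for some $c'>0$.

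Choose $y$ according to $f^T_*\mu^s_{x_{-T}}$, which is the conditional measure of $\mu$ on $(f^T\xi^s)(x)$. The probability that $y\in B(x)$ tends to $1$. By \eqref{asy}, \eqref{nondeg} and \eqref{open}, the following hold with probability at least $2c_0$:
\begin{itemize}
\item $y$ follows $x$ for time $n$, and $y\in\cC_n'(x)$;
\item $e^m\jet\Delta_{x,y}$ is within $o(1)$ of a vector of $V(x)$ with norm in $[c_1,1/c_1]$.
\end{itemize}
Here $c_1>0$ depends only on $\delta$. Let $K_x=\{v\in\cJ^-(x):c_1\le|\jet v|\le1/c_1\}$. By Lemma \ref{geo} and compactness, $e^m(Z(y)-Z(x))$ is within $o(1)$ of $\Theta_xK_x$.

\emph{Step 3: the displacement carries mass.}
We use the blow-ups defined by $\cC_n'$, and write $\sigma'_{n,y}$ for the corresponding laws of $Z$. Choose $R\ge4$ such that $\Theta_xK_x\subset B(0,R/2)$ outside a set of measure $\delta$. For small $b,\beta>0$, let $\mathcal T$ be the set of points $y$ such that
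\[
\sigma'_{n,y}(B(Z(y),be^{-m}))\le\beta\,\sigma'_{n,y}(B(Z(y),Re^{-m})).
\]
Given $b$, by \eqref{doub} we can choose $\beta$ so that $\mu(\mathcal T)\le c_0\delta$ for all $n$ and $m$. The partitions $f^T\xi^s$ increase with $T$. By Doob's maximal inequality, outside a set of $x$ of measure $\delta$, the conditional measure of $\mathcal T$ in $(f^T\xi^s)(x)$ is at most $c_0$ for all $T$ simultaneously. So some point $y$ of Step 2 is not in $\mathcal T$.

Thus, with probability at least $1-C\delta$, the blow-up at $x$ gives the closed $2b$-neighborhood of $\Theta_xK_x$ at least $\beta$ times the mass of $B(0,1)$. This property passes to the limit. Letting $b\to0$, we see that $\supp\tau$ meets $K_x$ with probability at least $1-C\delta$. Since $\delta$ is arbitrary, the proposition follows.
\end{proof}

\section{Entropy estimates and the proof of Theorem \ref{D}}\label{s7}

Put $d_l=\dim E_l$, and consider the following property:
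\begin{equation}\tag{$*$}\label{star}
\text{in every limit family, almost surely, }\{v(x):v\in\Inv(\tau)\}\supset E_{k+1}(x)\oplus\dots\oplus E_j(x).
\end{equation}
Fix $\beta$ with $\max(\lambda_{j+1},0)<\beta<\lambda_j$, and take $\varepsilon$ small in terms of $\beta$. Write $\cF_n=\cC_n\vee\cZ_{\kappa_1n}$. We will estimate $H(\cP_0^L\mid\cF_n)$ from both sides, for $L=\lfloor\kappa_1n/\beta\rfloor$.

\subsection{The lower bound}

\begin{lemma}\label{window}
Assume \eqref{star}, and let $k<l\le j$. Uniformly over the integers $L$ with $(\lambda_l-2\varepsilon)L\ge\kappa_2n$,
\[
I(\cP_0^L;\cZ_{\kappa_2n}\mid\cF_n)\ge(\kappa_2-\kappa_1)\,n\,(d_{k+1}+\dots+d_l)-o(n).
\]
\end{lemma}

\begin{proof}
Put $d=d_{k+1}+\dots+d_l$ and $\mathcal S_x=\{v\in\cJ(x):v(x)\in S_l\}$. We first show that the future itinerary confines $Z$ to a thin slab parallel to $\Theta_x\mathcal S_x$.

Fix a typical $x$. Let $m\in[\kappa_1n,\kappa_2n]$, and let $y$ belong to the atom of $x$ in $\cC_n\vee\cZ_m\vee\cP_0^L$. By \eqref{first}, $\|\Delta_{x,y}\|=O(e^{-m})$. The points $w_t=\Phi_{x_t}^{-1}y_t$ stay in the charts for $0\le t\le L$. Lemma \ref{cone}, for the splitting $F_l\oplus S_l$ and $\alpha=\lambda_l-2\varepsilon$, gives
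\[
|w_t|\le Ce^{\alpha t}\max\big(e^{-\alpha L},|w_0^{S_l}|\big).
\]
Since $w_0$ lies on the graph of $\psi_{x,y}$, we have $|w_0^{S_l}|\le|\Delta_{x,y}(0)|+\sqrt\eta\,|w_0|$. Hence $|w_t|=O(e^{\alpha t-m})$.

Any limit of $e^mw_0$, as $n\to\infty$, therefore grows at most like $e^{\alpha t}$ under the derivative, and so it lies in $S_l$. In particular $w_0=\Delta_{x,y}(0)+o(e^{-m})$. By Lemma \ref{geo}, uniformly in $y$, $m$ and $L$,
\begin{equation}\label{slab}
d\big(Z(y)-Z(x),\ \Theta_x\mathcal S_x\big)=o(e^{-m}).
\end{equation}

Fix $K$, and a constant $R$ that is large in terms of $p$. Let $\Sigma_x$ be the set of points of $\overline B(0,R)$ within $Re^{-K}$ of $\Theta_x\mathcal S_x$. The information $I(\cP_0^L;\cZ_{m+K}\mid\cC_n\vee\cZ_m)$ is the mean relative entropy between the laws of $\cZ_{m+K}$ given $\cC_n\vee\cZ_m\vee\cP_0^L$ and given $\cC_n\vee\cZ_m$. The relative entropy of $\rho_1$ with respect to $\rho_2$ is at least $-\log\rho_2(\supp\rho_1)$. So by \eqref{slab}, outside a set of probability $o(1)$, it is at least
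\[
\log\frac{\tau_{n,m,x}(B(0,2R))}{\tau_{n,m,x}(\Sigma_x)}-\log\frac{\sigma_{n,x}(B(Z(x),2Re^{-m}))}{\sigma_{n,x}(Q)},
\]
where $Q$ is the cube of level $m$ containing $Z(x)$. Both logarithms are non-negative. By \eqref{doub}, the mean of the second is bounded independently of $K$.

By \eqref{star}, a limit measure $\tau$ is invariant under a $d$-dimensional subspace that meets $\Theta_x\mathcal S_x$ only at $0$. Translating along this subspace, we find $c(x,\tau)e^{Kd}$ disjoint copies of $\Sigma_x$ in $B(0,2R)$, all of the same mass, where $c(x,\tau)>0$ does not depend on $K$. The first logarithm is lower semicontinuous in $\tau$. By Fatou's lemma, the lower limit of the average over $m$ of $I(\cP_0^L;\cZ_{m+K}\mid\cC_n\vee\cZ_m)$ is therefore at least $Kd-o(K)$.

On the other hand, the chain rule gives
\[
\int_{\kappa_1n}^{\kappa_2n}I(\cP_0^L;\cZ_{m+K}\mid\cC_n\vee\cZ_m)\,dm\le K\,I(\cP_0^L;\cZ_{\kappa_2n}\mid\cF_n)+O(K^2).
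\]
Let $n\to\infty$, and then $K\to\infty$.
\end{proof}

\begin{lemma}\label{lower}
Assume \eqref{star}, and let $\theta=\kappa_2/\kappa_1$ and $L=\lfloor\kappa_1n/\beta\rfloor$. Then
\[
\liminf_{n\to\infty}\frac1LH(\cP_0^L\mid\cF_n)\ge h_k+\sum_{k<l\le j}d_l\Big(\frac{\lambda_l-2\varepsilon}{\theta}-\beta\Big).
\]
\end{lemma}

\begin{proof}
Put $n_0=n$ and $n_{s+1}=\lceil\theta n_s\rceil$. Stop at the first $N$ with $\kappa_1n_N>\lambda_{k+1}L$, and note that $N$ is bounded independently of $n$. The partition $\cF_{n_{s+1}}$ refines $\cF_{n_s}\vee\cZ_{\kappa_2n_s}$. Hence
\[
H(\cP_0^L\mid\cF_n)\ge\sum_{s<N}I(\cP_0^L;\cZ_{\kappa_2n_s}\mid\cF_{n_s})+H(\cP_0^L\mid\cF_{n_N}).
\]
For each $l$, the intervals $[\kappa_1n_s,\kappa_2n_s]$ that end before $(\lambda_l-2\varepsilon)L$ have total length at least $(\lambda_l-2\varepsilon)L/\theta-\beta L-O(1)$. Applying Lemma \ref{window} to each interval, with the largest possible $l\le j$, gives the sum in the statement.

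Next, $H(\cF_{n_N}\mid\xi^k)=o(n)$. For the cylinders this follows from \eqref{past}. For $\cZ_{\kappa_1n_N}$ it follows by dominated convergence, because the law of the bounded map $Z$ on each atom of $\xi^k$ is atomic. So the last term is at least $Lh_k-o(n)$, by \eqref{future}.
\end{proof}

\subsection{The upper bound}

\begin{lemma}\label{upper}
For $L=\lfloor\kappa_1n/\beta\rfloor$,
\[
\limsup_{n\to\infty}\frac1LH(\cP_0^L\mid\cF_n)\le h_k+\sum_{k<l\le j}\lambda_l\gamma_l\Big(1-\frac{\beta}{\lambda_l+3\varepsilon}\Big).
\]
\end{lemma}

\begin{proof}
For $0\le T\le L$, let $l(T)$ be the smallest $l\ge k$ such that $(\lambda_{l+1}+3\varepsilon)T\le\beta L$. By the choice of $\beta$, we have $l(T)\le j$.

Let $y$ belong to the atom of $x$ in $\cF_n\vee\cP_0^T$, and put $l=l(T)$. By \eqref{first}, $y$ is within $O(e^{-\beta L})$ of $W^k_{loc}(x)$, hence of $W^l_{loc}(x)$. Its orbit stays in the charts up to time $T$. There, the distance to the graph of $W^l_{loc}$, measured along $S_l$, is multiplied at each step by at most $e^{\lambda_{l+1}+2\varepsilon}$. So $d(y_T,W^l_{loc}(x_T))\to0$ as $n\to\infty$, uniformly in $y$ and $T$, for almost every $x$.

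Given $\delta>0$, we can thus apply Lemma \ref{thin} to $\zeta=f^T(\cF_n\vee\cP_0^T)$. For a suitable $K$ and all large $n$, it gives
\[
H(\cP_{T+1}^{T+K}\mid\cF_n\vee\cP_0^T)\le K(h_{l(T)}+\delta).
\]
Sum over the multiples $T$ of $K$. We have $h_{l(T)}=h_k+\sum_{k<l\le l(T)}\lambda_l\gamma_l$, and an index $l>k$ satisfies $l\le l(T)$ exactly when $T>\beta L/(\lambda_l+3\varepsilon)$. Letting $\delta\to0$ gives the lemma.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{D}}

Suppose that item 3 fails. For a limit family $(P_x)$, define
\[
U=U_{x,\tau}=\Inv(\tau)+\big(\Span(\tau)\cap\cJ^-(x)\big),
\]
and let $m_x$ be the law of this space under $P_x$.

By Lemma \ref{cent} and Propositions \ref{prod} and \ref{inv}, $\tau$ is almost surely a product along the Oseledets splitting at $x$. Since $P_{x'}=P_x$, it is also a product along the splitting at $x'$, for $\mu^k_x$-almost every $x'$. The factor $\cJ^{\ge0}$ is the same at both points. Lemma \ref{shear} then gives $U_{x,\tau}=U_{x',\tau}$, so that $m_x=m_{x'}$. By Proposition \ref{stable}, $U$ contains a non-zero field of $\cJ^-(x)$, and the value of this field at $x$ lies in $E^s(x)$.

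Thus $(m_x)$ is an invariant system of fields. By Lemma \ref{shear}, $U$ is a sum of subspaces of the Oseledets spaces of $\cJ(x)$. With Lemma \ref{J}, this gives all the properties asserted for item 2, except the one about $E_{k+1}\oplus\dots\oplus E_j$.

Suppose first that \eqref{star} fails, for some choice of the constants and some limit family. The spaces $U$ and $\Inv(\tau)$ have the same components of positive exponent. So the set
\[
\Omega=\{(x,U):U(x)\not\supset E_{k+1}(x)\oplus\dots\oplus E_j(x)\}
\]
has positive measure. It is invariant under the measure preserving map $\hat f(x,U)=(f(x),f_*U)$.

Let $\hat\xi$ be the partition with atoms $\xi^k(x)\times\{U\}$. Its conditional measures are the $\mu^k_x$, because $m_x$ is constant along the leaf. The partitions $\hat f^{-t}\hat\xi$ increase to the partition into points, and by invariance the $L^2$-norm of $\mathbb E(1_\Omega\mid\hat f^{-t}\hat\xi)$ does not depend on $t$. Hence $\Omega$ is $\hat\xi$-measurable. By ergodicity, the $m_x$-measure of its fiber is constant. Restricting $m_x$ to $\Omega$ and normalizing gives an invariant system as in item 2.

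Suppose now that \eqref{star} holds for every choice of the constants. Compare Lemmas \ref{lower} and \ref{upper}, and let $\varepsilon\to0$ and $\theta\to1$. We obtain
\[
\sum_{k<l\le j}d_l(\lambda_l-\beta)\le\sum_{k<l\le j}\gamma_l(\lambda_l-\beta).
\]
Since $\lambda_l>\beta$ and $\gamma_l\le d_l$ for each of these indices, item 1 follows. \qed

\end{document}
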